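\documentclass{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:} }{\hfill$\Box$\medskip}
\newcommand{\w}{\omega}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Sharp asymptotics of the reconstruction threshold for the hardcore model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study reconstruction for the hardcore model on the $k$-regular tree. The threshold fugacity was known to lie between $(\ln 2-o(1))\ln^2k/(2\ln\ln k)$ and $(e+o(1))\ln^2k$. We show that it equals
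\[
e^{\gamma_*}\ln^2k\left[1-\frac{\kappa}{(\ln\ln k)^2}\left(1+\frac{3+o(1)}{2\ln\ln\ln k}\right)\right],
\]
where $\gamma_*\in(2\sqrt2-2,1)$ and $\kappa>0$ are determined by a fixed point equation with no parameters. In fact we obtain the correction to all orders in $1/\ln\ln\ln k$. We also note the consequences for independent sets in random regular graphs.
\end{abstract}

\section{Introduction}

A Markov model on an infinite tree has reconstruction if the states at level $n$ remain informative about the state at the root as $n\to\infty$. The onset of reconstruction is predicted to mark the clustering transition of random constraint satisfaction problems~\cite{MM,KMRSZ}, and several recent sampling algorithms work up to this point~\cite{GZ,GSZ}. Locating it means deciding when a recursion on probability distributions has a non-trivial fixed point. This is especially hard when linear stability does not give the answer.

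The hardcore model on the $k$-regular tree, in which an independent set $I$ has weight $\lambda^{|I|}$, is such a case for large $k$. Write $\lambda_R(k)$ for its threshold. Brightwell and Winkler~\cite{BW} proved $\lambda_R\le(e+o(1))\ln^2k$ and Martin~\cite{Mar} proved $\lambda_R\ge e-1$. Bhatnagar, Sly and Tetali~\cite{BST,BST2} raised the lower bound to $(\ln2-o(1))\ln^2k/(2\ln\ln k)$. Our main result closes the remaining gap, identifies the leading constant, and determines the corrections to it. To state it let
\[
\Phi(z,t)=1+6z-6tz^2+12\sum_{j\ge1}\Big(j+\frac{z^2}{2j}-\sqrt{j^2+z^2}\Big),\qquad
\Psi(t)=\max_{0\le z\le1}\Phi(z,t).
\]
The series is $O(z^4)$, so $\Psi(t)=1+\frac3{2t}+O(t^{-4})$ as $t\to\infty$.

\begin{maintheorem}\label{t:main}
There are constants $\gamma_*\in(2\sqrt2-2,1)$, $\kappa>0$ and $\kappa'\in\R$ such that the hardcore model on the $k$-regular tree has reconstruction threshold
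\[
\lambda_R(k)=e^{\gamma_*}\ln^2k\left[1-\frac{\kappa\,\Psi(\ln\ln\ln k+\kappa')}{(\ln\ln k)^2}+O\Big(\frac1{(\ln\ln k)^{2.1}}\Big)\right].
\]
\end{maintheorem}

The leading constant is described as follows. There is exactly one symmetric probability measure $\mu_*$ on $\R$ whose characteristic function satisfies
\begin{equation}\label{e:mustar}
\hat\mu_*(\xi)=\exp\Big(-2\int\sqrt{1+e^{-u}}\,\big[1-\cos(\xi\ln(1+e^u))\big]\,\mu_*(du)\Big),
\end{equation}
and
\begin{equation}\label{e:gammastar}
\gamma_*=2\int\big(\sqrt{1+e^{-u}}-e^{-u/2}\big)\,\mu_*(du).
\end{equation}
The constant $\kappa$ is expressed through $\mu_*$ in~(\ref{e:kappa}). We do not have closed forms for these constants. Since $\gamma_*<1$, the theorem improves the upper bound of~\cite{BW} as well as the lower bound of~\cite{BST}.

\subsection{The Hardcore Model}

On a finite graph the hardcore model with \emph{fugacity} $\lambda$ gives the indicator $\sigma$ of an independent set a probability proportional to $\lambda^{\sum_v\sigma_v}$. On the $k$-regular tree we consider its translation invariant Markov Gibbs measure. Let $\w>0$ solve
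\[
\lambda=\w(1+\w)^{k-1}.
\]
The root $o$ has state $1$ with probability $\w/(1+2\w)$. All children of a vertex in state $1$ have state $0$. The children of a vertex in state $0$ have state $1$ independently with probability $\w/(1+\w)$. In this parameter, Theorem~\ref{t:main} places the threshold at
\[
\w_R=\frac1k\Big[\ln k+\ln\ln k+\gamma_*-\frac{\kappa\,\Psi(\ln\ln\ln k+\kappa')}{(\ln\ln k)^2}+O\big((\ln\ln k)^{-2.1}\big)\Big].
\]
We write $\p^i,\E^i$ for probability and expectation given $\sigma_o=i$, and $\sigma(n)$ for the configuration at level $n$.

\subsection{The reconstruction problem}

The model has \emph{non-reconstruction} if $\p[\sigma_o=1\mid\sigma(n)]\to\p[\sigma_o=1]$ in probability, and \emph{reconstruction} otherwise. By Mossel~\cite[Proposition 12]{Mos}, non-reconstruction at one fugacity implies non-reconstruction at every smaller one. This defines $\lambda_R(k)$. It therefore suffices to examine one fugacity on each side of the claimed value.

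\subsection{Related Work}

Reconstruction always holds above the Kesten--Stigum bound~\cite{KS}, and for the Ising model that bound is the threshold~\cite{BRZ,EKPS}. For the hardcore model and for colourings at large degree, reconstruction begins much earlier. Sly~\cite{Sly} located the critical degree for $q$-colourings at $q(\ln q+\ln\ln q+O(1))$. Sly and Zhang~\cite{SZ} showed that the $O(1)$ term stays strictly below $1$, its value at the freezing threshold.

Budzynski and Semerjian~\cite{BS} studied colourings and hypergraph bicolourings by non-rigorous methods. They characterised this term through a limiting functional equation and estimated it numerically as $0.871$. Equation~(\ref{e:mustar}) is a limiting problem of the same kind, and reweighting by the square root of the likelihood ratio is also an idea used in their work. We expect that $\gamma_*$ is their constant, which would give $e^{\gamma_*}\approx2.39$, but we neither prove nor use this.

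The bound of~\cite{BST} comes from computing posteriors on three levels and then showing that a small amount of information decays to zero. Lemma~\ref{l:tree}(c) below plays the role of their second step. We compare distributions in Blackwell's order~\cite{Bla} through their Bayes error curves, as Yu and Polyanskiy~\cite{YP} did for the Ising model.

Here is an outline of the proof. After reweighting, the law of the log-likelihood ratio has two peaks at distance $A=\ln\lambda$ from each other. At the threshold the lower peak tends to $\mu_*$, whose density decays like $u^{-2}$. The main step shows that for finite $A$ the tree recursion is very close to the limiting equation \emph{posed on a circle of length $A$}. Wrapping the tails of $\mu_*$ around this circle adds a density of order $A^{-2}$, which produces the second term of Theorem~\ref{t:main}. The total mass on the circle remains as a free parameter $z$, and optimising over it produces $\Psi$. A fixed point theorem supplies solutions to which this analysis applies, and an instability argument excludes all other non-trivial solutions below the threshold.

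\subsubsection*{Independent Sets in Random Regular Graphs}

For large $k$, the reconstruction thresholds on the tree and on the random $k$-regular graph coincide~\cite[Theorem 3]{BST2}, so Theorem~\ref{t:main} gives both. Galanis and Zhang~\cite{GZ} and Galanis, \v{S}tefankovi\v{c} and Zhang~\cite{GSZ} sample the hardcore model on these graphs in polynomial time whenever $\lambda<\lambda_R(k)$. The explicit range stated in those papers is that of~\cite{BST}. Theorem~\ref{t:main} extends it to $(e^{\gamma_*}-o(1))\ln^2k$.

\section{Proof of Theorem~\ref{t:main}}

Let $d=k-1$. The branches at the root of the $k$-regular tree are $d$-ary trees, and reconstruction on the two trees is equivalent. We work on the $d$-ary tree and put
\[
L=d\w,\qquad A=\ln\lambda,\qquad\gamma_0=\ln(\lambda/L^2).
\]
We assume that $k$ is large and $2\ln^2k\le\lambda\le3\ln^2k$. Then
\begin{equation}\label{e:params}
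A=2\ln\ln k+O(1),\qquad\gamma_0=\ln\frac{\lambda}{\ln^2k}+O\Big(\frac{\ln\ln k}{\ln k}\Big)>0.
\end{equation}
Constants $c,C>0$ are absolute, and $\tO(\cdot)$ hides a fixed power of $\ln A$.

For a signed measure $\nu$ on $\R$, let $\|\nu\|$ be its total variation, $[\nu](y)=|\nu|([y-1,y+1])$ its local mass, and $\hat\nu(\xi)=\int e^{i\xi u}\nu(du)$. Its images under $u\mapsto-u$ and $u\mapsto A-u$ are $\check\nu$ and $\nu^\dagger$. The sum of its translates by $A\mathbb Z$ is $\nu^A$. Functions are identified with densities.

Set $\ell(u)=\ln(1+e^u)$ and $p=p(u)=e^u/(1+e^u)$. We will use the operators
\begin{align*}
J\nu&=\int\big(p^{-1/2}\delta_{\ell(u)}-e^{-u/2}\delta_0\big)\nu(du),&N(\nu)&=\int\min(1,e^{u/2})\,\nu(du),\\
T\nu(\xi)&=\int\tau_\xi(u)\,\nu(du),&\tau_\xi(u)&=p^{-1/2}e^{i\xi\ell(u)}-e^{-u/2},\\
K\nu(\xi)&=\int\mathsf k(\xi,u)\,\nu(du),&\mathsf k(\xi,u)&=\cos\xi u-\re\big(\tau_\xi(u)+\tau_\xi(-u)\big).
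\end{align*}
Thus $T\nu=\widehat{J\nu}$ for compactly supported $\nu$, and $2\re T\nu=\hat\nu-K\nu$ for finite even $\nu$. From $\tau_\xi(u)=e^{-u/2}((1+e^u)^{1/2+i\xi}-1)$ we get $0<\tau_0(u)\le\min(1,e^{u/2})$ and
\begin{gather}
|\tau_\xi|\le C(1+|\xi|)^{1/2},\qquad|\tau_\xi'|\le C(1+|\xi|),\notag\\
|\tau_\xi(u)-e^{i\xi u}1_{u>0}|\le C(1+|\xi|)e^{-|u|/2},\label{e:tau}\\
|\mathsf k(\xi,u)|\le C(1+|\xi|)^{3/4}e^{-|u|/4},\qquad|\partial_\xi^n\mathsf k(\xi,u)|\le C_n(1+|\xi|)e^{-|u|/4}.\label{e:k}
\end{gather}

These operators become simple after smoothing by $G(v)=e^{-|v|/2}$, for which $\hat G(\xi)=(\frac14+\xi^2)^{-1}$. For a function $U$ define
\[
\cJ U(v)=1_{v>0}\sqrt{1-e^{-v}}\;U(\ln(e^v-1)),\qquad\cQ U(v)=\cJ U(|v|).
\]
We also set $\|\nu\|_\circ^2=\int p(1-p)(G*\nu)^2\,du$.

\begin{lemma}\label{l:basic} Let $U=G*\nu$.
\begin{enumerate}[a)]
\item If $\nu$ has compact support then $G*J\nu=\cJ U$.
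\item If $\nu$ is even and $[\nu]$ grows at most polynomially, then $|U-\cQ U|\le Ce^{-|v|}\,G*|\nu|$, and $U-\cQ U$ has Fourier transform $\hat G\,K\nu$.
\item If $\nu$ is even and $[\nu]$ is bounded, then $\int U(U-\cQ U)\ge\|\nu\|_\circ^2$ and
\[
|K\nu(0)|\le C\|\nu\|_\circ,\qquad|K\nu(\xi)-K\nu(0)|\le C|\xi|(1+\xi^2)\|\nu\|_\circ.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a) take $\nu=\delta_u$. Since $e^{x/2}G(v-x)=e^{-v/2}\min(e^x,e^v)$, both sides vanish for $v\le0$ and equal $e^{-(u+v)/2}\min(e^u,e^v-1)$ for $v>0$.

The function $G*|\nu|$ dominates $|U|$ and $|U'|$, and changes by a factor at most $e^{s/2}$ over a distance $s$. This gives the bound in b). The formula in b) holds for $\delta_u+\delta_{-u}$ by a), and in general by Fubini's theorem.

For c) use $2U(U-\cQ U)\ge U^2-(\cQ U)^2$. Integrate over $[-R,R]$, substitute $|v|=\ell(u)$ in the last term, and let $R\to\infty$. As $U$ is even and bounded, the limit is $\int(1-p^2-(1-p)^2)U^2=2\|\nu\|_\circ^2$. The same substitution in b) gives
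\[
\hat G(\xi)K\nu(\xi)=\int U(u)\big[\cos\xi u-p^{3/2}\cos\xi\ell(u)-(1-p)^{3/2}\cos\xi\ell(-u)\big]du.
\]
The bracket and its $\xi$-derivative are $O((1+|\xi|)(1+|u|)e^{-|u|})$, so the last two bounds follow by Cauchy--Schwarz.
\end{proof}

\subsubsection*{The tree recursion}

Let $R_n$ be $\w$ times the likelihood ratio of $\sigma(n)$ under $\p^1$ and $\p^0$. Bayes' rule gives $R_{n+1}=\lambda\prod_{i\le d}(1+R_n^{(i)})^{-1}$, where $R_n^{(i)}$ belongs to the $i$th child. Define the measure
\[
\Lambda_n(du)=Le^{-u/2}\,\p^1[\ln R_n\in du]
\]
on $\R$, so that $\Lambda_0=0$. Then $\p^0[\ln R_n\in du]=d^{-1}e^{-u/2}\Lambda_n(du)$, and the remaining $\p^0$-mass is at $R_n=0$. Hence $\delta_0+J\Lambda_n/d$ is the $\p^0$-law of $x=\ln(1+R_n)$ weighted by $e^{x/2}$. Under $\p^1$ all children are in state $0$, so $\Lambda_{n+1}=\cF\Lambda_n$, where
\[
\cF\Lambda=e^{-\gamma_0/2}B_d(\Lambda)^\dagger,\qquad B_n(\Lambda)=(\delta_0+J\Lambda/d)^{*n}.
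\]

Let $\cK$ be the set of positive measures on $[A-d\ell(A),A]$ with $\int e^{u/2}d\Lambda\le L$ and $\int e^{-u/2}d\Lambda\le d$. It is convex and weakly compact, and $B_n(\Lambda)\ge0$ on $\cK$. The map $\cF$ is continuous. It preserves $\cK$, because $\int e^{u/2}d\cF\Lambda=L$ and $\int e^{-u/2}d\cF\Lambda\le L\lambda^{-1}(1+\w)^d=d$. We write $\nu\preceq\nu'$ if $G*\nu\le G*\nu'$ pointwise.

\begin{lemma}\label{l:tree} The map $\cF$ on $\cK$ has the following properties.
\begin{enumerate}[a)]
\item In the order $\preceq$, $B_n(\Lambda)$ is increasing in $n$ and in $\Lambda$. In particular $\cF$ is increasing.
\item If $\cF$ has a fixed point with $N(\Lambda)\le3$, there is reconstruction.
\item If there is reconstruction, $\cF$ has a fixed point with $N(\Lambda)\le CA^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{l:basic}(a) gives $G*J\Lambda\ge0$ and
\begin{equation}\label{e:secant}
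G*\big(B_n(\Lambda')-B_n(\Lambda)\big)=\frac nd\int_0^1B_{n-1}\big((1-s)\Lambda+s\Lambda'\big)\,ds*\cJ\big(G*(\Lambda'-\Lambda)\big).
\end{equation}
This proves a). In b), induction gives $\Lambda_n\preceq\Lambda$, so $G*\Lambda_n(0)\le3$. Non-reconstruction would give $R_n\to\w$ and hence $G*\Lambda_n(0)\to L$.

For c), backward martingale convergence gives $R_n\to R$ almost surely. So $\Lambda_n$ tends to a fixed point $\Lambda$, and $R$ is not $\p^1$-almost surely equal to $\w$. Put $x=\E^1R$ and $t=L\,\E^1(1+R)^{-1}$. Since $\E^1[\w/R]\le1$, Jensen's inequality gives $x>\w$, and it also gives $t\ge L/(1+x)$. The recursion gives $x=\lambda(1-t/d)^d$. Therefore
\[
\frac{x-\w}x\le\ln\frac x\w\le d\ln\Big[(1+\w)\Big(1-\frac\w{1+x}\Big)\Big]\le L(x-\w).
\]
Thus $1/L\le x\le\lambda e^{-t}$, and $t\le2A$. In particular $\int_{u<0}e^{u/2}d\Lambda\le2t\le4A$.

Fix $v\in[0,A]$ and let $m=\p^1[\ln R\in[v,v+1]]$. Let $X_1,\dots,X_{d+1}$ be independent with the $\p^0$-law of $\ln(1+R)$. Then $A-\sum_{i\le d}X_i$ has the $\p^1$-law of $\ln R$. Let $\Omega$ be the event $\sum_{i\le d+1}X_i\in[A-1,A+2]$. We have $\p^0[\ln R\in[v,v+1]]\ge\w e^{-v-1}m$, so exchangeability gives
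\[
(\ln2)\,\w e^{-v-1}m^2\le\E[X_{d+1};\Omega]\le\frac{A+2}d\,\p[\Omega].
\]
The second inequality also shows that $X_{d+1}\le1$ on at least half of $\Omega$. Hence $\p[\Omega]\le2\p^1[R\le e^2]\le Ct/L$. It follows that $\Lambda([v,v+1])^2\le L^2e^{-v}m^2\le CA^2$. Summing over integers $v$ proves c).
\end{proof}

\subsubsection*{The limiting equation}

Let $\phi(h)=h-1-\ln h$. Define $W:[0,\infty)\to(0,1]$ by $\phi(W(s))=s^2$. This function is smooth with bounded derivatives, and $W(s)=1-\sqrt2s+O(s^2)$. For an even probability measure $\mu$ and a number $\gamma$, equations~(\ref{e:mustar}) and~(\ref{e:gammastar}) together say that $\hat\mu=\exp(-\gamma+2\re T\mu)$, that is,
\begin{equation}\label{e:limit}
\phi(\hat\mu(\xi))=\gamma-1+K\mu(\xi)\qquad(\xi\in\R).
\end{equation}

\begin{lemma}\label{l:limit}
Equation~(\ref{e:limit}) has a unique solution $(\mu_*,\gamma_*)$, and $2\sqrt2-2<\gamma_*<1$. The function $h_*=\hat\mu_*$ is smooth on $[0,\infty)$, and it and its derivatives decay faster than any power. Moreover $h_*(\xi)=1-c_*|\xi|+O(\xi^2)$, where
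\[
c_*^2=\int\big[p^{-1/2}\ell(u)^2+(1-p)^{-1/2}\ell(-u)^2-u^2\big]\mu_*(du)>0.
\]
The measure $\mu_*$ has a smooth density with integrable derivatives, equal to $c_*/(\pi u^2)+O(u^{-4})$ at infinity.
\end{lemma}

\begin{proof}
The even probability measures with $1-\hat\mu(\xi)\le B|\xi|$ for all $\xi$ form a compact convex set. Map $\mu$ continuously to the infinitely divisible law given by the right side of~(\ref{e:mustar}). Its characteristic function is positive. If $B$ is a large constant and $|\xi|\le1/B$, it equals
\[
\exp\big(\hat\mu(\xi)-1-K\mu(\xi)+K\mu(0)\big)\ge e^{-B|\xi|-C\xi^2}\ge1-B|\xi|.
\]
So the set is preserved, and the Schauder--Tychonoff theorem gives a solution.

Suppose that $(\mu_1,\gamma_1)$ and $(\mu_2,\gamma_2)$ are solutions with $\gamma_1\le\gamma_2$. By infinite divisibility, $\int_0^1\hat\mu_1^s\hat\mu_2^{1-s}ds$ is the characteristic function of a probability measure $\bar\mu$. Taking Fourier transforms shows that $U=G*(\mu_1-\mu_2)$ satisfies
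\[
U=\bar\mu*\big((\gamma_2-\gamma_1)G+\cQ U\big).
\]
Now $U$ vanishes at infinity. If it had a negative minimum, $\cQ U$ would exceed that minimum everywhere, contradicting the display. So $U\ge0$. As $\int U=0$, we get $U=0$, and the solutions agree.

With $p=\sin^2\theta$ we have $\tau_0(u)+\tau_0(-u)=\tan\frac\theta2+\tan(\frac\pi4-\frac\theta2)$. This lies in $(2\sqrt2-2,1)$ for $u\ne0$ and equals $2\sqrt2-2$ at $0$. Since $\mu_*\ne\delta_0$, the bounds on $\gamma_*$ follow.

The function $D_*=K\mu_*-K\mu_*(0)$ is smooth and even with $D_*''(0)=c_*^2$. This is positive because $u=\ell(u)-\ell(-u)$. From $h_*=W(\sqrt{D_*})$ we get the behaviour at $0$. Pitman's theorem~\cite[Theorem 8.1.10]{BGT} states that $1-h_*(\xi)\sim c_*|\xi|$ implies $\mu_*(|u|>v)\sim2c_*/(\pi v)$. For large $\xi$, restrict the integral in~(\ref{e:mustar}) to $-1.1\ln\xi\le u\le-\ln\xi$. This gives $-\ln h_*(\xi)\ge c\,\xi^{0.35}/\ln\xi$. Hence $\mu_*$ has a smooth density and $h_*<1$ away from $0$.

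The derivatives of $h_*$ are controlled by~(\ref{e:k}) and $h_*'=-h_*D_*'/(1-h_*)$. The claims about the density follow by integrating $\frac1\pi\int_0^\infty h_*(\xi)\cos\xi u\,d\xi$ and its $u$-derivatives by parts.
\end{proof}

Next we solve the linearisation of~(\ref{e:limit}). Put $V_*=h_*/(1-h_*)$.

\begin{lemma}\label{l:linear}
Let $H$ be even and continuous with $|H|\le CG$. There are a number $\beta_H$ and an even function $f_H=O((1+u^2)^{-1})$ such that
\[
Y_H:=\hat H/\hat G-K(\beta_H+f_H)\quad\text{satisfies}\quad Y_H(0)=0,\quad\hat f_H=V_*Y_H,\quad\hat f_H(0)=0.
\]
Moreover $\beta_G>0$.
\end{lemma}

\begin{proof}
Consider the positive operator $\mathcal PU=\mu_**\cQ U$. By Lemma~\ref{l:limit},
\[
1-\mathcal P1=\mu_**\big(1-\sqrt{1-e^{-|v|}}\big)\ge\frac c{1+v^2}\ge c'\,\mu_**|H|.
\]
Since $\sum_{n\ge0}\mathcal P^n(1-\mathcal P1)\le1$, the series $U=\sum_{n\ge0}\mathcal P^n(\mu_**H)$ defines a bounded even solution of $U=\mu_**(H+\cQ U)$. Its derivatives are bounded, so $U=G*g$ with $g=U/4-U''$ bounded. By Lemma~\ref{l:basic}(b), $F=H+\cQ U-U$ decays exponentially and $\hat F=\hat GY$, where $Y=\hat H/\hat G-Kg$. Also $U-\mu_**U=\mu_**F$, so
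\[
\frac1{2\pi}\int(h_*+\dots+h_*^n)\hat F\,d\xi=U(0)-\mu_*^{*n}*U(0)
\]
is bounded in $n$. As $\int V_*=\infty$ and $\int V_*|\hat F-\hat F(0)|<\infty$, we must have $\hat F(0)=0$.

Thus $V_*Y$ is even, smooth on $[0,\infty)$, rapidly decaying, and zero at $0$. Its inverse transform $f_H$ is $O((1+u^2)^{-1})$. The bounded continuous function $U-G*f_H$ is unchanged by convolution with $\mu_*$. Since $\mu_*$ has a density, such a function is constant by the Choquet--Deny theorem~\cite{CD}. Calling the constant $4\beta_H$, we get $g=\beta_H+f_H$. When $H=G$ we have $U>0$ and $\int G*f_G=0$, so $\beta_G>0$.
\end{proof}

We can now define the second constant of Theorem~\ref{t:main}:
\begin{equation}\label{e:kappa}
\kappa=\frac{\pi c_*}{12\beta_G}.
\end{equation}

\subsubsection*{Reduction to a circle}

Let $w(v)=(1+\operatorname{dist}(v,A\mathbb Z))^{-2}$. Let $\chi$ equal $1$ to the left of $A/2-\sqrt A$, equal $0$ to the right of $A/2+\sqrt A$, and be linear in between. Fix $\zeta\in[0,\ln^2A]$. A pair with $\Lambda\in\cK$ and $\gamma\ge\gamma_0$ is called \emph{admissible} if $\Lambda=e^{(\gamma_0-\gamma)/2}\cF\Lambda$ and
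\begin{enumerate}[(i)]
\item $N(\Lambda)\le3$,
\item $G*\Lambda\le w\ln^3A$ on $[0,A]$,
\item $\int\chi\,d\Lambda^\dagger\le1+\pi c_*\zeta/A$.
\end{enumerate}
Given such a pair, put
\[
\rho=\Lambda^\dagger=e^{-\gamma/2}B_d(\Lambda),\quad\Lambda^-=(\chi\circ\ell)\Lambda,\quad\alpha=e^{-\gamma/2}\exp^*(J\Lambda^-),\quad\mu=\alpha*\check\alpha,
\]
where $\exp^*$ is the convolution exponential. By (i), these measures have bounded mass. Finally let
\[
\xi_j=\frac{2\pi j}A,\qquad h_j=\hat\mu(\xi_j)>0,\qquad a=\phi(h_0),\qquad h_0=1+\frac{2\pi c_*z}A,
\]
the last equation being the definition of $z$.

We write $\nu\simeq\nu'$ if $\int f\,d(\nu-\nu')=O(A^{-10})$ uniformly over $1$-Lipschitz $f$ with $|f|\le1$. This relation is preserved by reflections, by multiplication by $\chi$, and by convolution with measures of bounded mass.

Let $\Pi$ be the image of $p^{-1/2}\Lambda$ under $\ell$. Then $\int\min(1,x)\Pi(dx)\le C$, and $\alpha/\|\alpha\|$ is compound Poisson with jump measure $\chi\Pi$. For $f(y)=M_1(1+y)^{-2}+M_2$ with $M_1\ge1$ and $M_2\ge0$, we have
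\begin{equation}\label{e:subexp}
[\Lambda^-]\le f\ \text{ on }[0,\infty)\quad\Longrightarrow\quad[\alpha]\le Cf\ \text{ on }[0,\infty).
\end{equation}
Indeed, the sum of the jumps below $1$ has a uniform exponential tail. Among $n$ larger jumps, one is at least $1/n$ of their sum, so that sum contributes local mass at most $C^nn^3f/n!$.

\begin{lemma}\label{l:circle} Every admissible pair satisfies the following.
\begin{enumerate}[a)]
\item $\alpha([A-\sqrt A,\infty))=\tO(A^{-3})$, and
\begin{equation}\label{e:decomp}
\chi\rho\simeq\alpha-\vartheta,\qquad\Lambda^-\simeq\mu+\vartheta^\dagger-\check\alpha*\vartheta+P_2^\dagger.
\end{equation}
Here $\|\vartheta\|=\tO(A^{-2})$ and $[\vartheta]=\tO(A^{-5/2})$, while $P_2\ge0$, $\|P_2\|\le C$ and $P_2^\dagger([-\sqrt A,\infty))=\tO(A^{-3})$.
\item $z\le\zeta+\tO(A^{-1})$. If (iii) is an equality then $z=\zeta+\tO(A^{-1})$.
\item For all $j\in\mathbb Z$,
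\begin{gather}
\phi(h_j)=\gamma-1+K\mu^A(\xi_j)+b_j,\label{e:circle}\\
|b_j|\le\tO(1)\Big[\big(\sqrt a+\min(1,|\xi_j|)\big)r_j+(1+|\xi_j|)A^{-3}\Big],\label{e:err}
\end{gather}
where $\sup_jr_j=\tO(A^{-2})$ and $\frac1A\sum_j\hat G(\xi_j)^2r_j^2=\tO(A^{-9/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_1=(1-\chi)\Pi$ and $P=\alpha*\exp^*(\Pi_1)$. We first show that $\rho\simeq P$. By (i), $|\int f\,dJ\Lambda|\le C\|f\|_{C^1}$. Also
\[
\exp^*(J\Lambda/d)-B_1(\Lambda)=d^{-2}\,J\Lambda*J\Lambda*\int_0^1(1-s)\exp^*(sJ\Lambda/d)\,ds.
\]
The measures $B_1(\Lambda)$ and $\exp^*(sJ\Lambda/d)$ are positive with mass at most $e^{3/d}$. Replacing the $d$ factors one at a time, we find that the integrals of $f$ against $B_d(\Lambda)$ and $\exp^*(J\Lambda)$ differ by $O(\|f\|_{C^2}/d)$. Mollifying gives $O(d^{-1/2})$ for bounded Lipschitz $f$. Finally $P$ is $e^{-\gamma/2}\exp^*(J\Lambda)$ times a scalar $1+O(e^{-A/5})$.

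By (ii) and~(\ref{e:subexp}) we have $[\alpha](y)=\tO((1+y)^{-2})$ for $y\ge0$. The same bound holds for $[P]$ and $[\Pi]$ on $[2,0.6A]$. In particular $\int_{x\le0.6A}x\,\Pi(dx)=\tO(1)$, and so $\int y\,\alpha(dy)=\tO(1)$.

Define $\vartheta=\alpha-\chi P$. It vanishes below $A/2-\sqrt A$, since $P=\alpha$ there. We use the compound Poisson identities $y\alpha=(x\chi\Pi)*\alpha$ and $yP=(x\Pi)*P$. They show that $y\,\vartheta(dy)$ is the image under $y=x+s$ of
\[
x\,\Pi(dx)\big[\chi(x)\alpha(ds)-\chi(x+s)P(ds)\big].
\]
The part with $s>A/4$ has local mass $\tO(A^{-2})$ and total mass $\tO(A^{-1})$. For $s\le A/4$ the bracket is $(\chi(x)-\chi(x+s))\alpha(ds)$. This difference of values of $\chi$ is at most $s/\sqrt A$, and its suprema over unit intervals sum to at most $Cs$. It is supported where $[x\Pi]=\tO(A^{-1})$. So this part has local mass $\tO(A^{-3/2})$ and total mass $\tO(A^{-1})$. Dividing by $y\ge A/3$ gives the bounds on $\vartheta$.

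Write $\bar\alpha(y)=\alpha([y,\infty))$. Since $\alpha=\vartheta$ from $A/2+\sqrt A$ on, we have $\bar\alpha(A/2+\sqrt A)=\tO(A^{-2})$, and hence $\bar\alpha(A/2-2\sqrt A)=\tO(A^{-3/2})$. Splitting the next integral at $x=A/2-2\sqrt A$ gives
\[
\bar\alpha(A-\sqrt A)\le\frac2A\int x\chi(x)\,\bar\alpha(A-\sqrt A-x)\,\Pi(dx)=\tO(A^{-3}).
\]

Now write $P=\alpha+\alpha*\Pi_1+P_2$. The mass of $P_2$ below $A+\sqrt A$ comes from two jumps in $[A/2-\sqrt A,A/2+2\sqrt A]$, so it is $\tO(A^{-3})$. Because $1-\chi(u)=\chi(A-u)$,
\[
\Lambda-\Lambda^-\simeq\Pi_1\simeq(\chi\rho)^\dagger\simeq(\alpha-\vartheta)^\dagger.
\]
Therefore $\Lambda\simeq P^\dagger\simeq\alpha^\dagger+\check\alpha*(\alpha-\vartheta)+P_2^\dagger$, and subtracting proves a). Part b) follows from $h_0=\|\alpha\|^2$ and $\|\alpha\|=\int\chi\,d\rho+\tO(A^{-2})$.

For c), apply $T$ to~(\ref{e:decomp}) and use~(\ref{e:tau}). Both $\vartheta^\dagger$ and $\check\alpha*\vartheta$ have mass $\tO(A^{-3})$ below $\sqrt A$, so for them $T$ may be replaced by the Fourier transform. Since $e^{i\xi_jA}=1$, at $\xi=\xi_j$ we obtain
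\[
\gamma+\ln h_j=2\re T\Lambda^-=h_j-K\mu+2\re\big[(1-\overline{\hat\alpha})\hat\vartheta\big]+\tO\big((1+|\xi|)A^{-3}\big).
\]
By a), replacing $K\mu$ with $K\mu^A$ causes an error of the same order. Also $|1-\hat\alpha(\xi)|\le C\sqrt a+\tO(\min(1,|\xi|))$. Take $r_j=|\hat\vartheta(\xi_j)|$. By Parseval's identity the weighted sum of $r_j^2$ equals $\int_0^A(G*\vartheta^A)^2\le C\|\vartheta\|\sup[\vartheta^A]=\tO(A^{-9/2})$.
\end{proof}

Equation~(\ref{e:circle}) is the limiting equation on a circle. Its first consequence is that the assumed bounds (i) and (ii) improve themselves.

\begin{lemma}\label{l:improve}
There is $c_1>0$ such that every admissible pair has $h_j<1$ for $0<|\xi_j|\le c_1$. Moreover
\begin{equation}\label{e:alpha}
[\alpha](y)\le C\big((1+y)^{-2}+A^{-2}\ln^2A\big)\qquad(y\ge0),
\end{equation}
and the inequalities (i) and (ii) are strict.
\end{lemma}

\begin{proof}
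Let $D=\gamma-1+K\mu^A+A^{-5/2}$. It is even, and its first four derivatives are bounded on $[-1,1]$ by an absolute constant. By~(\ref{e:err}), $|b_0|\le a/2+\tO(A^{-3})$, so $D(0)$ is comparable to $a+A^{-5/2}$.

The law $\alpha/\|\alpha\|$ gives mass at least $c$ to $[0,C]$, since $\int\min(1,x)\Pi(dx)\le C$. If $h_0\ge\frac12$ it follows that $\mu([-C,C])\ge c$. As $\partial_\xi^2\mathsf k(0,u)>0$, we then have $D(\xi)-D(0)\ge c\xi^2$ for $|\xi|\le c_1$, with $c_1$ small. If $h_0<\frac12$ then $D(0)\ge c$. In both cases
\begin{equation}\label{e:D}
D(\xi)\ge c\,(D(0)+\xi^2)\qquad(|\xi|\le c_1).
\end{equation}

Suppose $h_j\ge1$ with $0<|\xi_j|\le c_1$. Then $1\le h_j\le h_0\le1+\tO(A^{-1})$, so $\phi(h_j)\le a=\tO(A^{-2})$. Now~(\ref{e:circle}) gives $c\xi_j^2\le|b_j|+|b_0|=\tO(A^{-2})|\xi_j|$, which is impossible.

Choose an even Schwartz function $\psi\ge1_{[-1,1]}$ with $\hat\psi$ supported in $[-c_1,c_1]$. Then $[\mu^A](v)\le\frac1A\sum_j\hat\psi(\xi_j)h_j\cos\xi_jv$. In this sum $h_j=W(\sqrt{\phi(h_j)})$, except that for $j=0$ the two may differ by $CA^{-1}\ln^2A$. By~(\ref{e:circle})--(\ref{e:err}) and~(\ref{e:D}),
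\[
\Big|W\big(\sqrt{\phi(h_j)}\big)-W\big(\sqrt{D(\xi_j)}\big)\Big|\le C\,\frac{|b_j|+A^{-5/2}}{\sqrt{D(\xi_j)}}\le\tO(r_j)+\frac{CA^{-5/2}}{A^{-5/4}+|\xi_j|}.
\]
By Cauchy--Schwarz these errors contribute $\tO(A^{-9/4})$ in total.

Taylor's formula and~(\ref{e:D}) show that on $[-c_1,c_1]$
\[
|(\sqrt D)'|\le C,\qquad|(\sqrt D)''|\le C\,\frac{D(0)+\xi^4}{(D(0)+\xi^2)^{3/2}}.
\]
So the second derivative of $\hat\psi\,W(\sqrt D)$ is bounded in $L^1$, and its inverse transform is $O((1+v^2)^{-1})$. Poisson summation now gives
\[
[\mu]\le[\mu^A]\le C(w+A^{-2}\ln^2A).
\]
By~(\ref{e:decomp}) the same bound holds for $[\Lambda^-]$ on $[0,\infty)$, and~(\ref{e:subexp}) gives~(\ref{e:alpha}). Recall that $\Lambda\simeq\Lambda^-+(\alpha-\vartheta)^\dagger$. The part of $\Lambda$ on $(-\infty,0]$ contributes at most $3e^{-v/2}$ to $G*\Lambda(v)$ for $v\ge0$. Hence $G*\Lambda\le Cw\ln^2A$ on $[0,A]$. Finally $N(\Lambda)\le\|\mu\|+\|\alpha\|+o(1)\le2+o(1)$.
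\end{proof}

\subsubsection*{Solving the equation on the circle}

For $j\ne0$ let $1/V_j$ be the average of $1/h-1$ over the interval between $h_j$ and $h_*(\xi_j)$, and set $1/V_0=0$. For $j\ne0$ we have $1/V_j\ge1-\frac12(h_j+h_*(\xi_j))$. So Lemma~\ref{l:improve} and $h_j\le h_0\le1+o(1)$ give
\begin{equation}\label{e:V}
0<V_j\le C(1+|\xi_j|^{-1})\qquad(j\ne0).
\end{equation}
For an even $A$-periodic signed measure $\nu$ let $\nu_j=\int_{[0,A)}e^{i\xi_ju}\nu(du)$. We identify a function of $\xi$ with its sequence of values at the $\xi_j$. For sequences $s$ define
\begin{align*}
(\cL\nu)_j&=\frac{\nu_j}{V_j}+K\nu(\xi_j),&\langle\nu,s\rangle&=\frac1A\sum_j\hat G(\xi_j)^2\nu_js_j,\\
\cE(\nu)^2&=\|\nu\|_\circ^2+\frac1A\sum_j\hat G(\xi_j)^2\frac{\nu_j^2}{V_j},&\|s\|_\star^2&=s_0^2+\frac1A\sum_{j\ne0}\frac{(s_j-s_0)^2}{\xi_j^2+\xi_j^4}.
\end{align*}
Let $q(\xi)=(1+4\xi^2)e^{-\xi^2}$, so that $q(0)=1$ and $\hat Gq$ is Gaussian.

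\begin{lemma}\label{l:stable}
If $\|\cL\nu\|_\star<\infty$ then
\begin{enumerate}[a)]
\item $\cE(\nu)^2\le\langle\nu,\cL\nu\rangle$, and $|\langle\nu,s\rangle|\le C\cE(\nu)\|s\|_\star$ for every $s$;
\item $|\nu_0|/A\le C\|\cL\nu\|_\star$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $U=G*\nu$ in its Fourier series. Lemma~\ref{l:basic} gives $\langle\nu,K\nu\rangle=\int_\R U(U-\cQ U)\ge\|\nu\|_\circ^2$, which is the first claim. Likewise $\langle\nu,q\rangle$ is the integral of $U$ against a Gaussian, so $|\langle\nu,q\rangle|\le C\|\nu\|_\circ$. The sequence $s-s_0q$ vanishes at $j=0$. So Cauchy--Schwarz and~(\ref{e:V}) give $|\langle\nu,s-s_0q\rangle|\le C\cE(\nu)\|s\|_\star$, proving a).

Now take $s=\cL\nu$. Part a) gives $\cE(\nu)\le C\|s\|_\star$. For $j\ne0$,
\[
\nu_j=V_j\big[(s_j-s_0)-(K\nu(\xi_j)-K\nu(0))\big].
\]
By~(\ref{e:V}), Lemma~\ref{l:basic}(c) and Cauchy--Schwarz, the terms $j\ne0$ contribute $O(\|s\|_\star)$ to $\langle\nu,q\rangle$. The whole sum is also $O(\|s\|_\star)$, and the term $j=0$ is $16\nu_0/A$.
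\end{proof}

\begin{proposition}\label{p:relation}
There is a constant $c_0$ such that admissible pairs satisfy the following.
\begin{enumerate}[a)]
\item If $\gamma-\gamma_*=O(A^{-2})$ then $z=\tO(1)$.
\item If $z=\tO(1)$ then
\[
\gamma=\gamma_*-\frac{4\kappa}{A^2}\,\Phi(z,\ln A+c_0)+\tO(A^{-17/8}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{l:limit}, for $|u|\le A/2$ the density of $\mu_*^A-\mu_*$ is
\[
\sum_{n\ne0}\frac{c_*}{\pi(u+nA)^2}+O(A^{-4})=\frac{\pi c_*}{3A^2}+O\big((1+|u|)A^{-3}\big).
\]
Accordingly we put
\[
\eps=\gamma-\gamma_*,\qquad\nu=\mu^A-\mu_*^A+\frac{\pi c_*}{3A^2},\qquad\text{so that}\quad\nu_0=\frac{2\pi c_*}A\Big(z+\frac16\Big).
\]
Then $K\nu=K\mu^A-K\mu_*+O((1+|\xi|)A^{-3})$. We absorb this error into $b$, which preserves~(\ref{e:err}). Subtracting~(\ref{e:limit}) from~(\ref{e:circle}) gives
\begin{equation}\label{e:Lnu}
\cL\nu=a1_{j=0}-\eps-b,\qquad\|b\|_\star=\tO\big(A^{-9/4}+A^{-3/2}\sqrt a\big).
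\end{equation}
Lemma~\ref{l:stable}(a) and the upper bound $z\le\tO(1)$ give
\[
\cE(\nu)^2\le C\cE(\nu)(|\eps|+\|b\|_\star)+\tO(A^{-2})\,a.
\]
The equation for $j=0$ gives $a\le|\eps|+\|b\|_\star+C\cE(\nu)$. Together these imply
\begin{equation}\label{e:eta}
\cE(\nu)+a\le C\eta,\qquad\eta:=|\eps|+A^{-2}\ln^CA.
\end{equation}
This proves a).

From now on $z=\tO(1)$, so $a=\tO(A^{-2})$ and $\|b\|_\star=\tO(A^{-9/4})$. Along any sequence with $k\to\infty$ the measures $\mu$ are tight, by~(\ref{e:alpha}) and Lemma~\ref{l:circle}(a), and their mass tends to $1$. By~(\ref{e:circle}), $\gamma$ is bounded and every limit point of $(\mu,\gamma)$ solves~(\ref{e:limit}). Uniqueness gives $\eps\to0$, and so $\eta\to0$.

We next compare $V_j$ with $V_*(\xi_j)$. For $j\ne0$ let $t_j=\ln(h_j/h_*(\xi_j))=\nu_j+\nu_j/V_j$. Then
\begin{equation}\label{e:t}
|t_j|\le C\min\Big((1+|\xi_j|)^{1/2},\ \eta\,\frac{(1+|\xi_j|)^4}{|\xi_j|}\Big).
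\end{equation}
The first bound comes from the bound on $|\tau_\xi|$. The second comes from~(\ref{e:V})--(\ref{e:eta}) and Lemma~\ref{l:basic}(c). Splitting the sum at $|\xi_j|=\eta^{1/2}$ and $\eta^{-1/4}$, we get
\begin{equation}\label{e:tsum}
\frac1A\sum_{j\ne0}\frac{t_j^2}{(1+|\xi_j|)^{5/2}}\le C\eta^{1/8}.
\end{equation}
Directly from the definition of $V_j$,
\begin{equation}\label{e:ratio}
\Big|\frac{V_*(\xi_j)}{V_j}-1\Big|=\frac{|t_j/(e^{t_j}-1)-1|}{1-h_*(\xi_j)}\le C|t_j|(1+|\xi_j|^{-1}).
\end{equation}

We now build an approximate solution of~(\ref{e:Lnu}). Define the functions
\[
m(u)=\frac1{2\pi}\int V_*q\,(1-\cos\xi u)\,d\xi,\qquad m_A(u)=\frac1A\sum_{j\ne0}V_jq(\xi_j)(1-\cos\xi_ju).
\]
Then $\cL m_A=1_{j=0}-q+Km_A$. By~(\ref{e:tsum}), (\ref{e:ratio}) and a Riemann sum estimate, $|m_A-m|\le C\eta^{1/16}(1+u^2)$. So~(\ref{e:k}) gives $\|Km_A-Km\|_\star\le C\eta^{1/16}$.

Define $H$ by $\hat H=\hat G\,(q-Km)$. By Lemma~\ref{l:basic}(b), it satisfies the hypothesis of Lemma~\ref{l:linear}. For $F\in\{G,H\}$ let $g_F=\beta_F+f_F^A$. Then
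\[
(\cL g_F)_j=\frac{\hat F}{\hat G}(\xi_j)+Y_F(\xi_j)\Big(\frac{V_*(\xi_j)}{V_j}-1\Big)1_{j\ne0}+O\big((1+|\xi_j|)A^{-2}\big).
\]
By~(\ref{e:k}), $|Y_F(\xi)|\le C\min(|\xi|,|\xi|^{3/4})$. So~(\ref{e:tsum}) and~(\ref{e:ratio}) give $\|\cL g_F-\hat F/\hat G\|_\star\le C\eta^{1/16}$. Combining these estimates with~(\ref{e:Lnu}),
\[
\big\|\cL\big(\nu+\eps g_G-a(g_H+m_A)\big)\big\|_\star\le C\eta^{17/16}+\tO(A^{-9/4}).
\]
Let $S=\frac1A\sum_{j\ne0}V_jq(\xi_j)=O(\ln A)$. Lemma~\ref{l:stable}(b) yields
\begin{equation}\label{e:zero}
\frac{2\pi c_*}{A^2}\Big(z+\frac16\Big)+\beta_G\eps-a(\beta_H+S)=O(\eta^{17/16})+\tO(A^{-9/4}).
\end{equation}
Since $\beta_G>0$ and $\eta\to0$, this forces $\eta=\tO(A^{-2})$. The right side is then $\tO(A^{-17/8})$.

It remains to evaluate $S$. We have $2a=(2\pi c_*z/A)^2(1+\tO(A^{-1}))$. Let $0<|j|\le\sqrt A$. Subtracting coordinate $0$ of~(\ref{e:Lnu}) from coordinate $j$ gives $\phi(h_j)=\phi(h_*(\xi_j))+a+\tO(A^{-2}|\xi_j|)$. Hence
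\[
1-h_j=\frac{2\pi c_*}A\sqrt{j^2+z^2}\,\big(1+\tO(|\xi_j|)\big),\qquad V_j=\frac A{\pi c_*(|j|+\sqrt{j^2+z^2})}+\tO(1),
\]
while $V_*(\xi_j)=A/(2\pi c_*|j|)+O(1)$. For $|j|>\sqrt A$, replacing $V_j$ by $V_*(\xi_j)$ changes $S$ by $\tO(A^{-1})$, by~(\ref{e:t}) and~(\ref{e:ratio}).

The function $V_*q-e^{-|\xi|}/(c_*|\xi|)$ is integrable and of bounded variation. So $\frac1A\sum_{j\ne0}(V_*q)(\xi_j)=(\ln A+c_2)/(\pi c_*)+O(A^{-1})$ for a constant $c_2$. Altogether,
\[
\pi c_*S=\ln A+c_2+2\sum_{j\ge1}\Big(\frac1{j+\sqrt{j^2+z^2}}-\frac1{2j}\Big)+\tO(A^{-1/2}).
\]
Put $c_0=c_2+\pi c_*\beta_H$. Then~(\ref{e:zero}) becomes
\[
-\beta_G\eps=\frac{\pi c_*}{3A^2}\,\Phi(z,\ln A+c_0)+\tO(A^{-17/8}),
\]
which is b).
\end{proof}

\subsubsection*{Excluding other fixed points}

The fixed point of Lemma~\ref{l:tree}(c) need not be admissible. To deal with it, we show that an admissible pair with large $z$ is unstable, so that this fixed point cannot lie above it.

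\begin{lemma}\label{l:unstable}
Let $(\Lambda,\gamma)$ be admissible with $\zeta=\ln^2A$, with equality in (iii), and with $\gamma-\gamma_0\ge A^{-3}$. Then every fixed point $\Lambda'\succeq\Lambda$ of $\cF$ has $N(\Lambda')\ge A^3$.
\end{lemma}

\begin{proof}
Split $\rho$ as $\chi\rho+(\chi\Lambda)^\dagger$ and use~(\ref{e:decomp}). This gives
\[
\int\Big(1-\frac yA\Big)_+d\rho=\|\alpha\|-\frac1A\int\min(y,A)\,d\alpha+\frac1A\int\min(u_+,A)\,d\mu+\tO(A^{-2}).
\]
We have $\min((y-y')_+,A)\ge\min(y,A)-\min(y,y',A)$ and $\|\alpha\|\ge1$. So the right side is at least $\|\alpha\|-\frac1A\int_0^A\bar\alpha(s)^2ds-\tO(A^{-2})$. The last integral is $O(1)$ by~(\ref{e:alpha}) and Lemma~\ref{l:circle}(a). Hence the left side is at least $1+cA^{-1}\ln^2A$.

Let $I=[20\ln A,A-20\ln A]$ and $\rho'=e^{-\gamma/2}B_{d-1}(\Lambda)\simeq\rho$. The operator $\mathcal Hf=1_I(\rho'*f)^\dagger$ on $L^2(I)$ is self-adjoint and preserves positivity. By the previous paragraph,
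\[
\frac1{|I|}\int_I\mathcal H1_I=\int\Big(1-\frac y{|I|}\Big)_+d\rho'\ge1+\frac{c\ln^2A-C\ln A}A\ge1+\frac1A.
\]
The spectral theorem and Jensen's inequality give $\int_I\mathcal H^{2n}1_I\ge(1+1/A)^{2n}|I|$.

Put $U=G*\Lambda$, $\Delta=G*(\Lambda'-\Lambda)\ge0$ and $\theta=e^{(\gamma-\gamma_0)/2}-1\ge A^{-3}/2$. Since $\cF\Lambda=(1+\theta)\Lambda$, equation~(\ref{e:secant}) and Lemma~\ref{l:tree}(a) give
\[
\Delta=(\bar\rho*\cJ\Delta)^\dagger+\theta U\quad\text{for some }\bar\rho\ge0\text{ with }\rho'\preceq\bar\rho\preceq(\Lambda')^\dagger.
\]
Suppose $\Delta\ge G*f$, where $f\ge0$ is supported on $I$ and $\int f\le A^4$. Then $\int e^{-u/2}f\le A^{-6}$. Since $p^{-1/2}G(v-\ell(u))\ge G(v-u)$, we get $\cJ\Delta\ge G*Jf\ge G*f-A^{-6}G$. Therefore
\[
\Delta\ge G*\mathcal Hf-A^{-6}(U+\Delta)+\theta U,
\]
which implies $\Delta\ge G*\mathcal Hf/(1+A^{-6})$.

As $\Delta\ge\theta U>0$, we may start from a small positive multiple of $1_I$ and iterate. The masses of the iterates are unbounded, so we reach an $f$ with $\Delta\ge G*f$ and $\int f>A^4$. On $[0,A]$ we have $\Delta\le G*\Lambda'\le N(\Lambda')$. Integrating over $[0,A]$ gives $AN(\Lambda')\ge A^4$.
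\end{proof}

\subsubsection*{Completing the proof}

We first construct admissible pairs, using the rescaling familiar from Schaefer's fixed point theorem. Fix $\zeta$, and let $\mathcal N(\Lambda)$ be the largest ratio of a left side to a right side in (i)--(iii). The map
\[
\Lambda\mapsto\frac{\cF\Lambda}{\max(1,\mathcal N(\cF\Lambda))}
\]
is continuous and preserves $\cK$. If $\Lambda'$ is a fixed point of $\cF$, it also preserves the compact convex set $\{\Lambda\in\cK:\Lambda\preceq\Lambda'\}$. By the Schauder--Tychonoff theorem it has a fixed point in each of these sets. Such a point gives an admissible pair with $\gamma=\gamma_0$ or $\mathcal N(\Lambda)=1$. By Lemmas~\ref{l:improve} and~\ref{l:circle}(b), this means that
\begin{equation}\label{e:alt}
\text{either }\gamma=\gamma_0,\quad\text{or (iii) is an equality and }z=\zeta+\tO(A^{-1}).
\end{equation}

Let $\kappa'=c_0+\ln2$ and
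\[
\lambda_\pm=\ln^2k\cdot\exp\Big(\gamma_*-\frac{\kappa\,\Psi(\ln\ln\ln k+\kappa')}{(\ln\ln k)^2}\pm\frac1{(\ln\ln k)^{2.1}}\Big).
\]
The function $\Psi$ is Lipschitz, so by~(\ref{e:params}) the choice $\lambda=\lambda_\pm$ gives
\[
\gamma_0=\gamma_A\pm(A/2)^{-2.1}+O(A^{-3}),\qquad\gamma_A:=\gamma_*-\frac{4\kappa}{A^2}\Psi(\ln A+c_0).
\]

Take $\lambda=\lambda_+$, and let $\zeta\in[0,1]$ maximise $\Phi(\cdot,\ln A+c_0)$. In the second case of~(\ref{e:alt}), Proposition~\ref{p:relation} would give $\gamma=\gamma_A+\tO(A^{-17/8})<\gamma_0$, contrary to admissibility. So $\gamma=\gamma_0$, and Lemma~\ref{l:tree}(b) gives reconstruction.

Now take $\lambda=\lambda_-$ and suppose that there is reconstruction. Let $\Lambda'$ be the fixed point of Lemma~\ref{l:tree}(c). With $\zeta=\ln^2A$, choose an admissible pair satisfying~(\ref{e:alt}) and $\Lambda\preceq\Lambda'$. In both cases $z=\tO(1)$, the first by Proposition~\ref{p:relation}(a).

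The series in $\Phi$ is $O(z^2\ln(2+|z|))$, so $\Phi(z,\ln A+c_0)\le-1$ when $1\le|z|=\tO(1)$. Also $\Phi(z,t)\le\Phi(|z|,t)$. Hence Proposition~\ref{p:relation}(b) gives
\[
\gamma\ge\gamma_A-\tO(A^{-17/8})\ge\gamma_0+A^{-3}.
\]
We are therefore in the second case of~(\ref{e:alt}). Lemma~\ref{l:unstable} then gives $N(\Lambda')\ge A^3$, which contradicts $N(\Lambda')\le CA^2$.

Thus $\lambda_-\le\lambda_R(k)\le\lambda_+$ for all large $k$, which proves Theorem~\ref{t:main}.\hfill$\Box$

\end{document}
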